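\documentclass[12pt]{amsart}

\usepackage{amssymb, amsfonts, amsmath, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Linear groups with quadratic Dehn function]{Conjugacy and isomorphism problems for linear groups with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented subgroup of $\SL_{16}(\Z)$ whose Dehn function is quadratic and whose conjugacy problem is unsolvable, so Rips's question has a negative answer even for linear groups. We use the same construction to show that the isomorphism problem is unsolvable among subgroups of $\SL_{16}(\Z)$ with quadratic Dehn function.
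\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely presented group, and let $\delta_\Gamma$ be its Dehn function. The word problem in $\Gamma$ is solvable exactly when $\delta_\Gamma$ is recursive. If $\delta_\Gamma$ is subquadratic, then $\Gamma$ is hyperbolic and has solvable conjugacy problem \cite{Gromov1987}, and the isomorphism problem is solvable among such groups \cite{DG}.

Rips asked whether a quadratic Dehn function still forces the conjugacy problem to be solvable. Olshanskii-Sapir showed that it does not \cite{OS2020}, and later that the isomorphism problem is unsolvable for groups with quadratic Dehn function \cite{OS2022}. Their groups are built from $S$-machines. To our knowledge no residually finite example has been given, and the following form of the question has remained open:

\begin{question}\label{question}
Are the conjugacy and isomorphism problems solvable for residually finite groups with quadratic Dehn function? Are they solvable at least for subgroups of $\SL_N(\Z)$ with quadratic Dehn function?
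\end{question}

Young showed that $\SL_N(\Z)$ has quadratic Dehn function when $N\geq 5$ \cite{Young2013}, and Grunewald-Segal solved the conjugacy problem in arithmetic groups \cite{GS}. Cornulier-Tessera showed that many metabelian linear groups have quadratic Dehn function \cite{CT}, and Noskov solved the conjugacy problem in finitely generated metabelian groups \cite{Noskov}.

Miller showed that both problems are unsolvable for finitely presented residually finite groups \cite{Miller1971}, and Bridson showed the same for finitely presented subgroups of right-angled Artin groups, which are linear over $\Z$ \cite{Bridson2013}. We know of no quadratic bound for these groups. For semidirect products of $\Z^n$ with a free group, Bogopolski-Martino-Ventura showed that the conjugacy problem can be unsolvable \cite{BMV}, and Zimmermann and Levitt showed that the isomorphism problem is unsolvable \cite{Zimmermann, Levitt}. However, such a product has exponential Dehn function as soon as one element acts with an eigenvalue off the unit circle \cite{Bridson1995}.

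We answer every part of Question \ref{question} in the negative:

\begin{theorem}\label{conjthm}
For each $d\geq 3$ there is a closed aspherical Riemannian manifold $M$ of dimension $5d+1$ whose fundamental group $\Gamma$ has the following properties.
\begin{enumerate}[(i)]
\item $\Gamma$ is an undistorted subgroup of $\SL_{4d+4}(\Z)$.
\item The Dehn function of $\Gamma$ is quadratic. Moreover, the universal cover of $M$ satisfies the Euclidean isoperimetric inequality for $k$-cycles whenever $1\leq k\leq d-2$.
\item For some $\gamma_0\in\Gamma$, no algorithm decides which elements of $\Gamma$ are conjugate to $\gamma_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{isothm}
For each $d\geq3$ there is a recursive sequence of finite presentations of groups $\Gamma_0,\Gamma_1,\Gamma_2,\dots$ such that the set $\{j\mid \Gamma_j\cong\Gamma_0\}$ is not recursive. Each $\Gamma_j$ is the fundamental group of a closed aspherical $(5d+1)$-manifold and satisfies (i) and (ii) of Theorem \ref{conjthm}.
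\end{theorem}

For example, when $d=3$ all of these groups can be taken to have the form
$$\Z[2\cos(2\pi/7)]^4\rtimes(\pi_1\Sigma\times\Z^2)\leqslant \SL_{16}(\Z),$$
where $\Sigma$ is a closed surface, $\pi_1\Sigma$ acts through $\SL_4(\Z)$, and $\Z^2$ acts as multiplication by units.

The unsolvability comes from Mihailova's fiber products acting on $\Z^4$, as in \cite{BMV, Levitt}. Our observation is that extending scalars to a totally real field and adjoining its units preserves this unsolvability, and makes the Dehn function quadratic for every action of the surface group. Filling by simultaneous contraction goes back to Gromov \cite{Gromov1993}. It was developed for metabelian groups in \cite{CT}, and contraction by units was applied to parabolic subgroups of arithmetic groups in \cite{BEW, Cesa}. We assemble our fillings by the method that Young used for the groups $\mathrm{Sol}_{2d-1}$ \cite{Young2014}.

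\subsection{Dehn Functions and Filling Volumes}
Fix a finite presentation of $\Gamma$. The \emph{area} of a word representing the identity is the least number of conjugates of relators and their inverses whose product is freely equal to it, and $\delta_\Gamma(\ell)$ is the largest area of such a word of length at most $\ell$. We call $\delta_\Gamma$ \emph{quadratic} if it lies between two positive multiples of $\ell^2$ for large $\ell$. This does not depend on the presentation.

A complete metric space satisfies the \emph{Euclidean isoperimetric inequality for $k$-cycles} if there is a constant $C$ such that every integral $k$-cycle of mass $V$ bounds an integral current of mass at most $CV^{(k+1)/k}$.

\subsection{Lipschitz Connectivity}
Give the unit sphere $S^k$ the restriction of the metric on $\R^{k+1}$. A metric space is \emph{Lipschitz $m$-connected} if there is a constant $C$ such that, for $0\leq k\leq m$ and all $L$, each $L$-Lipschitz map from $S^k$ to the space has a $CL$-Lipschitz extension to the unit ball. We may replace the ball with a Euclidean cube or simplex of any size. This changes $C$ by a factor depending only on the similarity class of the cube or simplex.

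A metric space has \emph{finite Nagata dimension} if there is a constant $C$ such that for each $s>0$ the space has a cover by sets of diameter at most $Cs$, with no set of diameter at most $s$ meeting more than $C$ of them.

\subsection{Constants}
The constant implicit in $O(\cdot)$ may depend on the field, group, representation and metric fixed in Section \ref{groups}. It never depends on a group element, on a map that is being extended, or on the Lipschitz constant of that map.

\section{Preliminaries}

\subsection{Torus bundles}\label{groups}
Fix a totally real number field $K$ of degree $d\geq3$, with ring of integers $\OO$ and embeddings $\sigma_1,\dots,\sigma_d:K\to\R$. Let $U$ be the group of totally positive units of $\OO$. By Dirichlet's unit theorem, the map $\log u=(\log\sigma_1(u),\dots,\log\sigma_d(u))$ identifies $U\cong\Z^{d-1}$ with a lattice in
$$A=\{a\in\R^d\mid a_1+\dots+a_d=0\}.$$

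The form $x_1^2+x_2^2-3x_3^2$ is anisotropic over $\mathbb{Q}$, so its integral orthogonal group acts cocompactly on the hyperbolic plane $Y$. Let $H\leqslant\SL_3(\Z)$ be a torsion-free subgroup of finite index which lies in the identity component of the real orthogonal group. Then $\Sigma=H\backslash Y$ is a closed orientable surface, and its genus $g$ can be made as large as we like. Fix $o\in Y$. In the hyperboloid model one sees that $\dist(o,ho)=O(1+\log\|h\|)$, where $\|h\|$ is the operator norm.

For any homomorphism $\rho:H\to\SL_n(\Z)$, let
$$\Gamma(\rho)=\OO^n\rtimes(H\times U),$$
where $(h,u)$ acts on $\OO^n$ by the matrix $u\rho(h)$. We write elements of $\Gamma(\rho)$ as triples $(\xi,h,u)$. Once $K$ and $H$ are fixed, a finite presentation of this semidirect product can be computed from the images under $\rho$ of the generators of $H$.

Choose a smooth, compactly supported function $\psi\geq0$ on $Y$ which is positive on a fundamental domain for $H$. For $y\in Y$, define a Euclidean norm on $\R^n$ by
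$$|v|_y^2=\sum_{h\in H}\psi(h^{-1}y)\,|\rho(h)^{-1}v|^2.$$
Then $|\rho(h)v|_{hy}=|v|_y$. The length of the gradient of $y\mapsto\log|v|_y$ is a continuous $H$-invariant function of $(y,[v])\in Y\times\R\mathrm{P}^{n-1}$, so it is bounded by some $\lambda$.

Let $W=Y\times A$ with the product metric, which is $CAT(0)$. For $b=(y,a)\in W$ and $1\leq i\leq d$, put $\|v\|_{i,b}=e^{-a_i}|v|_y$. With $\mu=\lambda+1$, we have
\begin{equation}\label{compare}
\|v\|_{i,b'}\leq e^{\mu\dist(b,b')}\|v\|_{i,b}\qquad\text{for all }b,b'\in W.
\end{equation}
Let $X=(\R^n)^d\times W$. We write its points as $(v,b)$ with $v=(v_1,\dots,v_d)$, and give it the Riemannian metric in which a tangent vector $(\dot v,\dot b)$ at $(v,b)$ has squared length
\begin{equation}\label{metric}
|\dot b|^2+\sum_{i=1}^d\|\dot v_i\|_{i,b}^2.
\end{equation}
The group $\Gamma(\rho)$ acts on $X$ by
$$(\xi,h,u)\cdot(v,y,a)=\Big(\big(\sigma_i(\xi)+\sigma_i(u)\rho(h)v_i\big)_{i=1}^d,\ hy,\ a+\log u\Big),$$
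and this action preserves \eqref{metric}. The subgroup $\OO^n$ acts as a lattice of translations of $(\R^n)^d$, and $H\times U$ acts freely, properly and cocompactly on $W$. Hence $M(\rho)=\Gamma(\rho)\backslash X$ is a closed manifold, which fibers over $\Sigma\times T^{d-1}$ with fiber the torus $T^{nd}$. Since $X$ is contractible, $M(\rho)$ is aspherical with fundamental group $\Gamma(\rho)$.

\begin{lemma}\label{linear}
The group $\Gamma(\rho)$ is isomorphic to an undistorted subgroup of $\SL_{nd+4}(\Z)$, and $X$ has finite Nagata dimension.
\end{lemma}

\begin{proof}
Let $N=nd+4$, and choose a $\Z$-basis of $\OO^n$. Elements of $U$ have norm $1$, so $u\rho(h)$ becomes an element of $\SL_{nd}(\Z)$. The map
$$\gamma=(\xi,h,u)\longmapsto\begin{pmatrix}u\rho(h)&\xi&0\\0&1&0\\0&0&h\end{pmatrix}\in\SL_N(\Z)$$
is an injective homomorphism. Let $\|\gamma\|$ be the operator norm of this matrix, and let $R=1+\log\|\gamma\|$.

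The numbers $\dist(o,ho)$ and $R_i=\log\max\{1,|\sigma_i(\xi)|_o\}$ are $O(R)$. As $\det\rho(h)=1$, some eigenvalue $\zeta$ of $\rho(h)$ has $|\zeta|\geq1$. Each $\sigma_i(u)\zeta$ is an eigenvalue of the matrix above, so $\sigma_i(u)\leq\|\gamma\|$. The coordinates of $\log u$ sum to zero, and therefore $|\log u|=O(R)$.

We join $x_0=(0,o,0)$ to $\gamma x_0$ as follows. For each $i$ in turn, move in $A$ to the nearest point with $a_i=R_i$, change $v_i$ from $0$ to $\sigma_i(\xi)$ along a segment of length at most $1$, and return to $a=0$. Then move in $W$ to $(ho,\log u)$. This path has length $O(R)$. By the \v{S}varc-Milnor lemma, the word length of $\gamma$ in $\Gamma(\rho)$ is $O(R)$.

Now $\log\|\gamma\|$ is at most a constant times the word length of $\gamma$ in $\SL_N(\Z)$, so $\Gamma(\rho)$ is undistorted. It is also at most a constant times the distance that $\gamma$ moves the base point of $\SL_N(\R)/\mathrm{SO}(N)$, so $X$ embeds quasi-isometrically in this symmetric space.

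Homogeneous Hadamard manifolds have finite Nagata dimension \cite{LS}. Pulling back covers of the symmetric space gives the required covers of $X$ at scales $s\geq1$. For $s<1$, take the balls of radius $s$ about a maximal $s$-separated subset of $X$. A set of diameter at most $s$ meets boundedly many of them by volume comparison, since $X$ covers a closed manifold.
\end{proof}

\subsection{Fiber products and undecidability}
Let $Q=\langle x_1,\dots,x_r\mid R_1,\dots,R_s\rangle$ be a finitely presented group, and let $F$ be the free group on $x_1,\dots,x_r$. The \emph{fiber product} of the presentation is
$$P=\{(p,q)\in F\times F\mid p\text{ and }q\text{ have the same image in }Q\}.$$
The next two theorems are classical. The first is from \cite{Mihailova, Grunewald}. For the second, see \cite[Sections 2 and 3]{Miller1992}.

\begin{theorem}[Mihailova, Grunewald]\label{fiber}
The group $P$ is generated by the $r+s$ elements $(x_i,x_i)$ and $(R_j,1)$. If $Q$ is infinite and $F\to Q$ is not injective, then $P$ is not finitely presented.
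\end{theorem}

\begin{theorem}[Novikov, Boone, Adian, Rabin]\label{rabin}
There is a finitely presented group $Q$ with unsolvable word problem. From a word $w$ in its generators one can compute a finite presentation of a group $Q_w$ which is trivial if $w=1$ in $Q$, and contains a copy of $Q$ otherwise. The numbers of generators and relators of $Q_w$ do not depend on $w$.
\end{theorem}

Fix an embedding $F\leqslant\SL_2(\Z)$, and let $F\times F$ act on $\Mat_2(\Z)=\Z^4$ by
$$(p,q)\cdot\eta=p\eta q^{-1}.$$
These linear maps have determinant $1$. If $(p,q)$ acts trivially, then $p=q$ is a scalar matrix, and so $p=q=1$ because $F$ is torsion-free. We may therefore regard $F\times F$ as a subgroup of $\SL_4(\Z)$.

Regard $\Sigma$ as the boundary of a handlebody, and let $\pi:H\to F_g$ be the resulting surjection onto the free group of rank $g$. Every outer automorphism of $F_g$ is induced by a homeomorphism of the handlebody \cite{McMillan, Griffiths}. Restricting to the boundary and correcting by an inner automorphism, we obtain for each $\alpha\in\mathrm{Aut}(F_g)$ some $\tilde\alpha\in\mathrm{Aut}(H)$ with
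\begin{equation}\label{lift}
\pi\circ\tilde\alpha=\alpha\circ\pi.
\end{equation}

\subsection{Filling spheres in the universal cover}

\begin{proposition}\label{mainprop}
For every homomorphism $\rho:H\to\SL_n(\Z)$, the manifold $X$ is Lipschitz $(d-2)$-connected.
\end{proposition}

We will prove Proposition \ref{mainprop} in Section \ref{secslice} for spheres on which some coordinate $v_i$ is constant, and in Section \ref{secgeneral} for all spheres. First we deduce the two theorems from it.

\begin{proof}[Proof of Theorem \ref{conjthm}]
We begin by checking (i) and (ii) for an arbitrary $\rho:H\to\SL_4(\Z)$. The manifold $M(\rho)$ has dimension $4d+2+(d-1)=5d+1$, and (i) is Lemma \ref{linear}.

Under the orbit map, a word of length $\ell$ representing the identity gives an $O(\ell)$-Lipschitz loop $\partial[0,1]^2\to X$. Since $d\geq3$, Proposition \ref{mainprop} extends it to an $O(\ell)$-Lipschitz map on $[0,1]^2$. Divide the square into $O(\ell^2)$ equal squares whose images have diameter at most $1$, and move the image of each vertex to a nearest orbit point. This fills the word with $O(\ell^2)$ loops of bounded length in the Cayley graph, each of which has bounded area. Thus $\delta_{\Gamma(\rho)}(\ell)=O(\ell^2)$. The matching lower bound holds because $\Gamma(\rho)$ retracts onto $U\cong\Z^{d-1}$ and $d-1\geq2$.

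Basso-Wenger-Young showed that a complete, Lipschitz $m$-connected metric space of finite Nagata dimension satisfies the Euclidean isoperimetric inequality for $k$-cycles when $1\leq k\leq m$ \cite{BWY}. Together with Lemma \ref{linear} and Proposition \ref{mainprop}, this gives the rest of (ii).

For (iii), let $Q$ have unsolvable word problem, and let $P\leqslant F\times F\leqslant\SL_4(\Z)$ be the fiber product of a finite presentation of $Q$. By Theorem \ref{fiber}, there is a surjection $\theta:F_g\to P$ when $g$ is large. Let $\rho=\theta\circ\pi$ and $\Gamma=\Gamma(\rho)$.

Each $w\in F$ is a matrix in $\Mat_2(\OO)=\OO^4$, so it defines an element $\gamma_w=(w,1,1)$ of $\Gamma$. A word for $\gamma_w$ can be computed from $w$ by multiplying matrices. Let $\gamma_0$ be the element defined in this way by the identity matrix. The conjugates of $\gamma_0$ are exactly the elements
$$(u\,pq^{-1},1,1)\qquad\text{with }u\in U\text{ and }(p,q)\in P.$$
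Suppose that $w=u\,pq^{-1}$. Taking determinants gives $u^2=1$, so $u=1$, and $w=pq^{-1}$ is trivial in $Q$. Conversely, if $w$ is trivial in $Q$, we can take $u=1$ and $(p,q)=(w,1)$. Hence $\gamma_w$ is conjugate to $\gamma_0$ if and only if $w=1$ in $Q$, which is undecidable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isothm}]
Let $Q$ and $Q_w$ be as in Theorem \ref{rabin}, and now let $r$ and $s$ be the numbers of generators and relators of $Q_w$. The fiber products $P_w$ of these presentations all lie in one group $F\times F\leqslant\SL_4(\Z)$, where $F$ has rank $r$.

Fix $H$ with $g\geq3r+s$, and choose disjoint subsets $E$ and $E'$ of a basis of $F_g$ with $|E|=r+s$ and $|E'|=2r$. Let $\theta_w:F_g\to F\times F$ send $E$ to the generators of $P_w$ in Theorem \ref{fiber}, and the other basis elements to $1$. Let $\theta_*$ send $E'$ to the generators $(x_i,1)$ and $(1,x_i)$ of $F\times F$, and the other basis elements to $1$. List the words in the generators of $Q$ as $w_1,w_2,\dots$, and put
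$$\Gamma_0=\Gamma(\theta_*\circ\pi),\qquad\Gamma_j=\Gamma(\theta_{w_j}\circ\pi)\quad(j\geq1).$$
Presentations of these groups can be computed from $j$, and we have already seen that the groups satisfy (i) and (ii). It remains to show that $\Gamma_j\cong\Gamma_0$ if and only if $w=w_j$ is trivial in $Q$.

Suppose that $w=1$ in $Q$. Then $\theta_w(E)$ generates $P_w=F\times F$. Multiply the elements of $E'$ by words in $E$ so that their images under $\theta_w$ become the generators $(x_i,1)$ and $(1,x_i)$. Then multiply the elements of $E$ by words in the new elements of $E'$ so that their images become trivial. Both steps replace a basis of $F_g$ with a basis, so $\theta_*=\theta_w\circ\alpha$ for some $\alpha\in\mathrm{Aut}(F_g)$. By \eqref{lift}, $\theta_*\circ\pi=\theta_w\circ\pi\circ\tilde\alpha$. Therefore $(\xi,h,u)\mapsto(\xi,\tilde\alpha(h),u)$ is an isomorphism $\Gamma_0\to\Gamma_j$.

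For the converse, we first show that in any $\Gamma(\rho)$ with $n=4$, every abelian normal subgroup $B$ lies in $\OO^4$. The image of $B$ in the surface group $H$ is abelian and normal, hence trivial. If $(\xi,1,u)\in B$, then $B$ contains the commutator $(u-1)\eta$ of this element with any $\eta\in\OO^4$. Since $B$ is abelian, $(u-1)^2\eta=0$ for all $\eta$, and so $u=1$.

Thus $\OO^4$ is the largest abelian normal subgroup, and the image of $\Gamma(\rho)$ in $\mathrm{Aut}(\OO^4)$ under conjugation is an isomorphism invariant of $\Gamma(\rho)$. This image is isomorphic to $\rho(H)\times U$, because $u\rho(h)=1$ implies $u^4=1$ and hence $u=1$.

For $\Gamma_0$ the invariant is $F\times F\times U$, which is finitely presented. Suppose that $w\neq1$ in $Q$. Then $Q_w$ contains $Q$, so it is infinite and not free. By Theorem \ref{fiber}, $P_w$ is not finitely presented, and neither is $P_w\times U$, which retracts onto it. Hence $\Gamma_j\not\cong\Gamma_0$.
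\end{proof}

\subsection{Distance estimates}
A \emph{slice} is a subset of $X$ of the form
$$Z=\{(v,b)\in X\mid v_i=c_i\text{ for all }i\in I\},$$
where $I$ is a nonempty subset of $\{1,\dots,d\}$ and $c_i\in\R^n$. Let $p_Z:X\to Z$ be the map which replaces $v_i$ with $c_i$ for each $i\in I$ and keeps the other coordinates.

\begin{lemma}\label{retraction}
The map $p_Z$ does not increase the lengths of paths. If for each $i\in I$ the point $x^i\in X$ has $v_i$-coordinate $c_i$, then for all $x\in X$,
$$\dist(p_Z(x),x)\leq2\sum_{i\in I}\dist(x,x^i).$$
\end{lemma}

\begin{proof}
The norms in \eqref{metric} do not depend on $v$, so applying $p_Z$ only deletes some terms from that sum. This proves the first statement.

Let $p_i$ be the map which replaces only $v_i$ with $c_i$. It is $1$-Lipschitz and fixes $x^i$, so $\dist(p_i(x),x)\leq2\dist(x,x^i)$. For any $x'\in X$, it follows that
$$\dist(p_i(x'),x)\leq\dist(x',x)+2\dist(x,x^i).$$
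Since $p_Z$ is the composition of the maps $p_i$, the second statement follows by induction on $|I|$.
\end{proof}

\begin{lemma}\label{distances}
Let $x=(v,b)$ and $x'=(v',b')$ be points of $X$, and let $D=\dist(x,x')$. Then
\begin{enumerate}[(i)]
\item $D\leq\dist(b,b')+\sum_i\|v_i-v_i'\|_{i,b}$, and
\item $\dist(b,b')\leq D$ and $\|v_i-v_i'\|_{i,b}\leq De^{\mu D}$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), move linearly from $(v,b)$ to $(v',b)$, and then along a geodesic in $W$. For (ii), note that the projection $X\to W$ is $1$-Lipschitz. A shortest path from $x$ to $x'$ therefore projects into the ball of radius $D$ about $b$. By \eqref{compare}, its $v_i$-coordinate has length at most $De^{\mu D}$ in the norm $\|\cdot\|_{i,b}$.
\end{proof}

\section{Spheres in a Slice}\label{secslice}

In this section we fill spheres of any dimension that lie in a single slice. Over a ball of radius $O(L)$ in $W$, the representation $\rho$ can distort the norms on the fibers by a factor exponential in $L$. Inside a slice we can cancel that factor by moving a distance $O(L)$ in $A$.

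\begin{lemma}\label{slicelemma}
Let $Z$ be a slice and $k\geq0$. Every $L$-Lipschitz map $f:S^k\to Z$ extends to an $O(L)$-Lipschitz map from the unit ball to $Z$. The implicit constant does not depend on $Z$.
\end{lemma}

\begin{proof}
Let $I$ be the set of indices of the coordinates which are constant on $Z$, and let $J$ be its complement. Choose $i_0\in I$, and let $t\in A$ have $t_{i_0}=1-d$ and all other coordinates equal to $1$. Note that $|t|\leq d$. For $b=(y,a)$, write $b+st=(y,a+st)$. The map $b\mapsto b+st$ is an isometry of $W$, and
\begin{equation}\label{contract}
\|\cdot\|_{j,b+st}=e^{-s}\|\cdot\|_{j,b}\qquad\text{for all }j\in J.
\end{equation}
Hence, for $s\geq0$, the map $\phi_s(v,b)=(v,b+st)$ preserves $Z$ and does not increase the lengths of paths in $Z$. By Lemma \ref{retraction}, any two points of $Z$ are joined by a shortest path which lies in $Z$. So $\phi_s$ is $1$-Lipschitz on $Z$.

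Write $f(z)=(v(z),b(z))$, fix $z_0\in S^k$, and let $f(z_0)=(v^0,b^0)$. The image of $f$ has diameter at most $2L$, so every $b(z)$ lies in the closed ball $\Omega\subset W$ of radius $2L$ about $b^0$. Lemma \ref{distances}(ii) gives
$$\|v_j(z)-v_j(z')\|_{j,b(z)}\leq e^{2\mu L}L|z-z'|.$$
Let $T=6\mu L$. Since $\diam\Omega\leq4L$, it follows from \eqref{compare} and \eqref{contract} that
\begin{equation}\label{small}
\|v_j(z)-v_j(z')\|_{j,b+Tt}\leq L|z-z'|
\end{equation}
for all $j\in J$, all $z,z'\in S^k$, and all $b\in\Omega$.

We now cone off $\phi_T\circ f$. Let $\beta_z:[0,1]\to\Omega$ be the constant speed geodesic from $b^0$ to $b(z)$, and for $0\leq s\leq1$ define
$$c(z,s)=\big(v^0+s(v(z)-v^0),\ \beta_z(s)+Tt\big)\in Z.$$
Since $W$ is $CAT(0)$, we have $\dist(\beta_z(s),\beta_{z'}(s))\leq sL|z-z'|$. Also $\beta_z$ has speed at most $2L$, and $|J|\leq d-1$. So Lemma \ref{distances}(i) and \eqref{small} give
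\begin{align*}
\dist(c(z,s),c(z',s))&\leq dLs\,|z-z'|,\\
\dist(c(z,s),c(z,s'))&\leq 2dL\,|s-s'|.
\end{align*}
Note that $c(z,0)$ does not depend on $z$, and that $c(z,1)=\phi_T(f(z))$.

For $1\leq s\leq2$, put $c(z,s)=\phi_{(2-s)T}(f(z))$. On this range $c$ is $L$-Lipschitz in $z$ and $dT$-Lipschitz in $s$, and $c(z,2)=f(z)$. Because
$$|sz-s'z'|^2=(s-s')^2+ss'|z-z'|^2,$$
these estimates show that $sz\mapsto c(z,s)$ is $O(L)$-Lipschitz on the ball of radius $2$. Rescaling that ball to the unit ball gives the extension of $f$.
\end{proof}

\section{Arbitrary Spheres}\label{secgeneral}

In this section we fill an arbitrary sphere of dimension $k\leq d-2$, by cutting the ball into pieces and mapping each piece into a slice. We use the cube $C=[0,1]^{k+1}$ in place of the ball, together with the following form of Whitney's decomposition.

\begin{lemma}\label{whitney}
The interior of $C$ has a locally finite triangulation $\mathcal{T}$ by Euclidean simplices which fall into finitely many similarity classes. For every $(k+1)$-simplex $\omega$ of $\mathcal{T}$ and every $q\in\omega$, the ratio $\dist(q,\partial C)/\diam\omega$ lies between two positive constants depending only on $k$.
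\end{lemma}

\begin{proof}
For $j\geq2$, the points whose distance to $\partial C$ lies in $[2^{-j},2^{-j+1}]$ form a layer, which is a union of dyadic cubes of side $2^{-j}$. Take the faces of these cubes as cells, using the smaller faces wherever two layers meet. Each cell is a cube whose boundary is a union of cells. Triangulate the cells in order of increasing dimension, by coning the boundary of each one to its center.

A simplex in layer $j$ lies in a cube of side $2^{-j}$ and has its vertices in $2^{-j-2}\Z^{k+1}$. Both assertions follow from this.
\end{proof}

A \emph{flag} is a nonempty set of simplices of $\mathcal{T}$ which is totally ordered by inclusion. Let $\mathcal{T}''$ be the second barycentric subdivision of $\mathcal{T}$. Its vertices correspond to flags, and its $m$-simplices correspond to chains of flags
$$\Phi_0\subsetneq\Phi_1\subsetneq\dots\subsetneq\Phi_m.$$
If such a simplex $\Delta$ lies in a $(k+1)$-simplex $\omega$ of $\mathcal{T}$, then every member of $\Phi_m$ is a face of $\omega$. By Lemma \ref{whitney}, the simplices $\Delta$ fall into finitely many similarity classes, and $\diam\omega=O(\diam\Delta)$ when $m\geq1$.

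\begin{proof}[Proof of Proposition \ref{mainprop}]
Let $0\leq k\leq d-2$, and let $f:\partial C\to X$ be $L$-Lipschitz. For each simplex $\tau$ of $\mathcal{T}$, choose a point $z_\tau\in\partial C$ nearest to the barycenter of $\tau$, and let $x_\tau=f(z_\tau)$. If $\tau$ is a face of a $(k+1)$-simplex $\omega$, then by Lemma \ref{whitney}, $z_\tau$ is within $O(\diam\omega)$ of every point of $\omega$. Therefore
\begin{equation}\label{near}
\dist(x_\tau,x_\omega)=O(L\diam\omega).
\end{equation}

Assign to $\tau$ the index $i(\tau)=1+\dim\tau$. Since $\dim\tau\leq k+1\leq d-1$, this index lies in $\{1,\dots,d\}$. (This is the reason for the bound on $k$.) Let $c_\tau\in\R^n$ be the $v_{i(\tau)}$-coordinate of $x_\tau$. The members of a flag $\Phi$ have distinct indices, so
$$Z_\Phi=\{(v,b)\in X\mid v_{i(\tau)}=c_\tau\text{ for all }\tau\in\Phi\}$$
is a slice. If $\Phi\subseteq\Phi'$, then $Z_{\Phi'}\subseteq Z_\Phi$.

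We will define a map $G$ from the interior of $C$ to $X$ by induction on the skeleta of $\mathcal{T}''$, in such a way that every simplex $\Delta=(\Phi_0\subsetneq\dots\subsetneq\Phi_m)$ satisfies
\begin{equation}\label{carrier}
G(\Delta)\subseteq Z_{\Phi_0}\qquad\text{and}\qquad G|_\Delta\text{ is }O(L)\text{-Lipschitz}.
\end{equation}

For a vertex $\Phi$, let $\tau$ be the smallest member of $\Phi$, and put $G(\Phi)=p_{Z_\Phi}(x_\tau)$. If this vertex lies in a $(k+1)$-simplex $\omega$ of $\mathcal{T}$, then Lemma \ref{retraction} and \eqref{near} give
\begin{equation}\label{vertex}
\dist(G(\Phi),x_\omega)\leq\dist(x_\tau,x_\omega)+2\sum_{\tau'\in\Phi}\dist(x_\tau,x_{\tau'})=O(L\diam\omega).
\end{equation}

Now let $\Delta=(\Phi_0\subsetneq\dots\subsetneq\Phi_m)$ with $m\geq1$, and suppose that \eqref{carrier} holds for the proper faces of $\Delta$. The smallest flag of each face contains $\Phi_0$, so $G(\partial\Delta)\subseteq Z_{\Phi_0}$. The map $G|_{\partial\Delta}$ is also $O(L)$-Lipschitz. For $m=1$, this follows from \eqref{vertex}. For $m\geq2$, it holds because the path metric on $\partial\Delta$ is bi-Lipschitz to the Euclidean metric, with a constant depending only on the similarity class of $\Delta$. Lemma \ref{slicelemma} now extends $G$ over $\Delta$ so that \eqref{carrier} holds. The induction has $k+1\leq d-1$ steps and involves finitely many similarity classes, so the implicit constants are uniform.

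The interior of $C$ is convex and $\mathcal{T}''$ is locally finite, so $G$ is $O(L)$-Lipschitz on the whole interior. It remains to compare $G$ with $f$. Let $q$ lie in a $(k+1)$-simplex $\omega$ of $\mathcal{T}$, and let $z\in\partial C$. By Lemma \ref{whitney}, $\diam\omega=O(|q-z|)$, and hence $|z_\omega-z|=O(|q-z|)$. By \eqref{carrier} and \eqref{vertex}, $\dist(G(q),x_\omega)=O(L\diam\omega)$. Therefore
$$\dist(G(q),f(z))\leq\dist(G(q),x_\omega)+L|z_\omega-z|=O(L|q-z|).$$
So $G$ and $f$ together form an $O(L)$-Lipschitz map $C\to X$ which extends $f$.
\end{proof}

\end{document}
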